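\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{qu}[theorem]{Question}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
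\numberwithin{equation}{section}

\title{A J{\o}rgensen--Thurston theorem for convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 2$ and $v>0$, we show that the indecomposable properly convex real projective $d$-manifolds of Hilbert volume at most $v$ are generalized Dehn fillings of finitely many properly convex manifolds of finite volume. Neither strict convexity nor relative hyperbolicity is assumed. The filling takes place along totally geodesic submanifolds with normal crossings, which have either codimension one, or codimension two and a rotating normal holonomy. In the absence of such submanifolds, we obtain an analogue of Wang's finiteness theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Dehn filling enters the theory of hyperbolic $3$-manifolds in two ways. Thurston's filling theorem produces infinitely many manifolds of bounded volume from a cusped one. The theorem of J{\o}rgensen and Thurston says that nothing else does: the hyperbolic $3$-manifolds of volume at most $v$ are all Dehn fillings of finitely many of them (see Chapter 5 of \cite{Thu}). In dimension $d\geq 4$, by Wang \cite{Wan}, only finitely many hyperbolic manifolds have volume at most $v$.

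\medskip

Let $\Sph^d=\Sph(V)$ be the sphere of rays of $V=\R^{d+1}$. A \emph{properly convex orbifold} is a quotient $M=\Om/\G$, where $\Om\subset\Sph^d$ is a properly convex domain and $\G$ is a discrete subgroup of $\mathrm{SL}^{\pm}(V)$ preserving $\Om$. Its \emph{volume} is measured with the Hilbert metric. We call $\Om$ and $M$ \emph{decomposable} if the cone over $\Om$ is a direct sum of two cones, and \emph{indecomposable} otherwise.

\medskip

When $\Om$ is \emph{strictly} convex, the picture is the hyperbolic one. Cooper, Long and Tillmann \cite{CLT} proved that a bound on the volume leaves finitely many topological types if $d\neq 3$, and the Dehn fillings of finitely many $3$-manifolds if $d=3$. Without strict convexity, Dehn filling reappears in higher dimension. Choi, Lee and Marquis \cite{CLM} found cusped hyperbolic orbifolds of dimension $4$ to $7$ with infinitely many properly convex fillings, and Lee, Marquis and Riolo \cite{LMR} built a closed properly convex $4$-manifold by filling. These examples belong to the first half of the three-dimensional theory. The subject of this paper is the second half.

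\begin{qu}\label{qu}
Is Dehn filling, in every dimension, the only source of infinite families of indecomposable properly convex manifolds of bounded volume?
\end{qu}

\begin{rem}
Decomposable manifolds must be left out. As observed in \cite{CLT}, the product of any closed properly convex manifold with a circle has properly convex structures of arbitrarily small volume.
\end{rem}

\subsection{Main results}

We answer Question \ref{qu} positively, with the following notion of filling. A \emph{section} of $\Om$ is a non-empty set $\Om\cap\Sph(E)$, where $E$ is a linear subspace of $V$. For $\g\in\G$, let $F_\g$ be the intersection of $\Om$ with the convex hull of the fixed points of $\g$ in $\overline\Om$. For example, if $\g$ is a loxodromic isometry of hyperbolic space, then $F_\g$ is its axis.

\begin{de}\label{def:filling}
A subset $N$ of $M=\Om/\G$, possibly empty, is a \emph{filling locus} if its preimage in $\Om$ is the union of a locally finite $\G$-invariant family of sections with the following properties.
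\begin{itemize}
\item Each member $F=\Om\cap\Sph(E)$ has codimension $1$ or $2$. It equals $F_\g$ for some $\g\neq1$ which commutes with a finite index subgroup of the stabilizer $\G_F$. In codimension $2$, the eigenvalues of $\g$ on $V/E$ are not real.
\item The family has normal crossings: the codimension of a non-empty intersection of distinct members is the sum of their codimensions.
\item If a member $F$ is a simplex, then it meets no other member and $F/\G_F$ is compact.
\end{itemize}
In that case, $M$ is a \emph{generalized Dehn filling} of any orbifold diffeomorphic to $M\smallsetminus N$.
\end{de}

A component of $N$ which is a $(d-2)$-torus with trivial normal bundle corresponds to the usual attachment of $\mathbb{D}^2\times\mathbb{T}^{d-2}$ to an end. A two-sided embedded closed hypersurface corresponds to the gluing of two ends. If $M$ is a manifold, then $\g$ has no fixed point in $\Om$, and so $F_\g$ is decomposable. Closed decomposable hypersurfaces do occur in indecomposable manifolds: see Benoist \cite{Ben} for tori, and Blayac and Viaggi \cite{BV} for other examples.

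\begin{theointro}\label{thmA}
For every $d\geq2$ and $v>0$, there is a finite set of properly convex $d$-manifolds of volume at most $v$, each with finitely many components, such that every indecomposable properly convex $d$-manifold of volume at most $v$ is a generalized Dehn filling of one of them.
\end{theointro}

Theorem \ref{thmA} comes from a compactness statement, which also holds for orbifolds. It says that the convergence of holonomies and of domains found in the examples of \cite{CLM} takes place in every family of bounded volume.

\begin{theointro}\label{thmB}
Let $M_n=\Om_n/\G_n$ be a sequence of indecomposable properly convex $d$-orbifolds of volume at most $v$. After passing to a subsequence, there are properly convex $d$-orbifolds $M^j=\Om^j/\G^j$, $j=1,\dots,k$, of total volume at most $v$, such that every $M_n$ is a generalized Dehn filling of $M^1\sqcup\dots\sqcup M^k$. Moreover, for each $j$, the pairs $(\Om_n,\G_n)$ can be conjugated so that:
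\begin{itemize}
\item The homomorphisms $\G^j\to\G_n$ induced by the embeddings $M^j\to M_n$ converge algebraically to the inclusion of $\G^j$ in $\mathrm{SL}^{\pm}(V)$.
\item The groups $\G_n$ converge to $\G^j$ in the Chabauty topology.
\item The sets $\overline{\Om_n}$ converge to $\overline{\Om^j}$ in the Hausdorff topology.
\end{itemize}
\end{theointro}

\begin{rem}
Hypersurfaces and disconnected limits are needed in Theorem \ref{thmB}, as one sees by pinching a separating geodesic of a hyperbolic surface.
\end{rem}

\begin{rem}
These theorems do not tell which fillings of a given manifold are properly convex. In particular, they do not address Question 1.1 of \cite{CLM}, which asks for a manifold all of whose long fillings are.
\end{rem}

\subsection{Classical fillings and finiteness}

For closed manifolds, the possible filling loci can be read from the fundamental group.

\begin{theointro}\label{thmC}
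Let $d\geq 2$ and $v>0$. Consider the closed indecomposable properly convex $d$-manifolds $\Om/\G$ of volume at most $v$, and the centralizers of the non-trivial elements of $\G$.
\begin{enumerate}
\item The manifolds for which all these centralizers have cohomological dimension at most $d-3$ fall into finitely many diffeomorphism types.
\item If all these centralizers are virtually abelian, then the filling locus of Theorem \ref{thmA} is a disjoint union of embedded closed flat manifolds of dimension $d-1$ or $d-2$.
\end{enumerate}
\end{theointro}

The second item applies when $\G$ is Gromov-hyperbolic relative to virtually abelian subgroups, as are the groups constructed in \cite{Ben,CLM}. The first one applies when, in addition, $d\geq4$ and these subgroups have rank at most $d-3$. It contains the finiteness theorem of \cite{CLT} for closed strictly convex manifolds of dimension at least $4$.

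\begin{rem}
A decomposable domain of dimension at most $2$ is a simplex. Hence a filling locus in a $3$-manifold is always a disjoint union of simple closed geodesics, tori and Klein bottles. In a $4$-manifold, the pieces of codimension $2$ are isolated embedded tori and Klein bottles.
\end{rem}

\subsection{Strategy and earlier work}

In the strictly convex case, the thin part is a disjoint union of tubes and cusps \cite{CLT,CM}. This fails in general, already for $\mathrm{SL}_3(\Z)$ acting on positive definite forms. We follow instead a scheme from non-positive curvature, due to Gromov \cite{BGS} and Gelander \cite{Gel}: remove the minimal sets of the short elements, and push what remains into the thick part along a flow.

The displacement functions of the Hilbert metric are ill-suited to this, since they can be constant on open sets. We replace them by a \emph{depth}: the time for which the heat equation on $\langle\g\rangle$ can be run backwards from a point without leaving $\Om$. The points of infinite depth form $F_\g$. We show that $F_\g$ is a section and that $\Om$ has a canonical linear projection onto it. For convex cocompact groups, related descriptions of minimal sets are due to Islam and Zimmer \cite{IZ}.

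Two steps then give Theorem \ref{thmB}. First, we transplant the flow of a geometric limit to $M_n$. This identifies the limit with a component of the complement of the sets $F_\g$. Second, we count points on the boundary of a deep tube around $F_\g$. If the volume is bounded, then the short elements must act irreducibly on the normal space. This accounts for the codimension, the rotation and the normal crossings.

\subsection{Organization of the paper}

Section \ref{sec:prel} contains the background. In Section \ref{sec:depth}, we define the depth, and in Section \ref{sec:cores}, we study the sets $F_\g$. The flow is built in Section \ref{sec:flow}. Section \ref{sec:deep} is devoted to deep tubes and Section \ref{sec:limits} to geometric limits. The main theorems are proved in Section \ref{sec:main}.

\section{Preliminary}\label{sec:prel}

\subsection{Hilbert geometry}

Let $C\subset V$ be the open cone over $\Om$, and let $\Aut(\Om)$ be its stabilizer in $\mathrm{SL}^{\pm}(V)$. We use the same letter for a point of $\Om$ and a vector of $C$ representing it. Write $x\leq y$ if $y-x\in\Cb$. The Hilbert metric satisfies $d_\Om(x,y)\leq R$ if and only if $x\leq y\leq e^{2R}x$ for suitable representatives. It is proper, its balls are convex, and $\Aut(\Om)$ acts properly by isometries.

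A linear map $P$ is \emph{positive} if $P(C)\subset C$. Such a map is $1$-Lipschitz on $\Om$. A linear form is \emph{non-negative} if it is so on $C$. We will use the Perron--Frobenius theorem: an automorphism of a non-zero closed convex cone containing no line has an eigenvector in that cone.

\begin{theorem}[Benz\'ecri \cite{Bz}]\label{benzecri}
The group $\mathrm{SL}^{\pm}(V)$ acts cocompactly on the space of pairs $(\Om,x)$ with $x\in\Om$, endowed with the Hausdorff topology.
\end{theorem}

In particular, the volume of a ball of radius $1/2$ is bounded below in terms of $d$.

\medskip

For $x\in C$, let $|w|_x=\min\{t\geq 0\mid -tx\leq w\leq tx\}$. This is a norm on $V$, and the operator norm $\|\cdot\|_x$ depends only on the ray of $x$. If $P$ is positive, then $\|P\|_x=|Px|_x$. For every linear map $P$ and every $g\in\Aut(\Om)$, we have
\begin{equation}\label{eq:norms}
\|P\|_y\leq e^{2d_\Om(x,y)}\|P\|_x,\qquad \|g\|_x\,\|g^{-1}\|_x=e^{2d_\Om(x,gx)},\qquad \|g^{\pm1}\|_x\geq1 .
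\end{equation}

\subsection{Thick points}

From now on, $\G$ is a discrete subgroup of $\Aut(\Om)$ and $M=\Om/\G$. A point $x$ is \emph{$\eps$-thick} if $\|\g-1\|_x\geq\eps$ for all $\g\in\G\smallsetminus\{1\}$.

\begin{lemma}\label{lem:packing}
Let $\eps,R>0$.
\begin{enumerate}
\item There is $m=m(d,\eps,R)$ such that, among any $m$ elements of $\Aut(\Om)$ moving a point $x$ by at most $R$, two satisfy $\|g^{-1}h-1\|_x<\eps$.
\item There is $c=c(d,\eps)$ such that, if $M$ has volume at most $v$, then the $\eps$-thick points of $M$ are covered by at most $cv$ balls of radius $1$ with $\eps$-thick centers.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:norms}, the elements in (1) lie in the ball of radius $e^{2R}$ of a normed space of dimension $(d+1)^2$, and $\|g^{-1}h-1\|_x\leq e^{2R}\|h-g\|_x$. So (1) follows from the pigeonhole principle. By (1), the ball of radius $1/2$ around an $\eps$-thick point maps to $M$ with bounded multiplicity, so the volume of its image is bounded below. For (2), take a maximal $1$-separated set of $\eps$-thick points of $M$.
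\end{proof}

\subsection{Small commutators}

The next lemma is the classical argument of Zassenhaus.

\begin{lemma}\label{lem:zass}
Let $a\leq\frac1{10(d+1)}$ and $\Sigma=\{\g\in\G\mid\|\g-1\|_x\leq a\}$. For $g,h\in\Sigma$,
\begin{equation}\label{eq:comm}
\|[g,h]-1\|_x\leq3\,\|g-1\|_x\,\|h-1\|_x .
\end{equation}
If two elements of $\Sigma$ do not commute, then there is a unipotent $u\in\G\smallsetminus\{1\}$ which commutes with $\Sigma$ and satisfies $\|u-1\|_x\leq3a^2$.
\end{lemma}

\begin{proof}
The identity $[g,h]-1=\big((g-1)(h-1)-(h-1)(g-1)\big)g^{-1}h^{-1}$ gives \eqref{eq:comm}. The set $\Sigma$ is finite. Among the non-trivial commutators of two of its elements, let $u=[g,h]$ be the closest to $1$. Then $u\in\Sigma$, and $u$ commutes with $\Sigma$ by \eqref{eq:comm} and minimality. Thus $g$ and $h$ preserve each generalized eigenspace of $u$, and $u$ has determinant $1$ on it. The eigenvalues of $u$ are therefore roots of unity of order at most $d+1$. They are within $3a^2$ of $1$, so they equal $1$.
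\end{proof}

\section{The depth of a point}\label{sec:depth}

\subsection{Definition}

For $\g\in\Aut(\Om)$, let $A_\g=\g+\g^{-1}-2$. For $t>0$,
$$e^{tA_\g}=\sum_{k\in\Z}p_t(k)\,\g^k ,$$
where $p_t(k)>0$ is the law at time $t$ of the random walk on $\Z$ which jumps to each neighbor at rate $1$. So $e^{tA_\g}$ is positive.

\begin{de}
The \emph{$\g$-depth} of $x\in\Om$ is
$$T_\g(x)=\sup\{t\geq0\mid e^{-tA_\g}x\in C\}\in(0,\infty].$$
\end{de}

Let $K_\g$ be the convex cone generated by the eigenvectors of $\g$ in $\Cb$, so that $F_\g=\Om\cap\Sph(K_\g)$.

\begin{lemma}\label{lem:depth}
The depth has the following properties.
\begin{enumerate}
\item $T_\g(x)\geq t$ if and only if $x\in e^{tA_\g}\Cb$. The depth is continuous in $(\Om,\g,x)$.
\item If $P$ is positive and commutes with $\g$, then $T_\g(Px)\geq T_\g(x)$. Moreover, $T_\g(e^{tA_\g}x)=T_\g(x)+t$ for $t\geq 0$.
\item $\bigcap_{t\geq 0} e^{tA_\g}\Cb=K_\g$. In particular, $F_\g=\{T_\g=\infty\}$.
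\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x=e^{tA_\g}\xi$ with $\xi\in\Cb$, and let $s>0$. A non-negative form which vanishes at $e^{sA_\g}\xi$ vanishes at every $\g^k\xi$, hence at $x$, hence is zero. So $e^{sA_\g}\xi\in C$ and $T_\g(x)\geq t$. The converse is clear. It follows that the depth is upper semicontinuous. It is lower semicontinuous by definition.

(2) This is immediate from the definition.

(3) We argue as Choquet and Deny \cite{CD}. The intersection $K'$ is a closed convex cone which contains $K_\g$ and satisfies $\g K'=e^{A_\g}K'=K'$. Let $y$ span an extreme ray of $K'$, and write $y=\sum_kp_1(k)\g^ky'$ with $y'\in K'$. Then $y'$ and $\g y'$ are proportional to $y$, so $y$ is an eigenvector.
\end{proof}

\subsection{Comparison with the operator norm}

Let $\sigma(\g)$ be the largest distance from $1$ to a complex eigenvalue of $\g$. Note that $\sigma(\g)\leq\|\g-1\|_x$.

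\begin{lemma}\label{lem:harnack}
There are constants $\kappa$ and $L_0$, depending only on $d$, such that:
\begin{enumerate}
\item If $\|\g-1\|_x\leq b\leq\frac12$, then $T_\g(x)\geq\frac1{3b^2}$.
\item If $L\geq L_0$, $\sigma(\g)\leq1/L$ and $T_\g(x)\geq L$, then $\|\g-1\|_x\leq\kappa/\sqrt L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $A_\g=\g^{-1}(\g-1)^2$, we have $\|A_\g\|_x\leq2b^2$. For $t=1/(3b^2)$, this gives $|e^{-tA_\g}x-x|_x\leq e^{2/3}-1<1$, so $e^{-tA_\g}x\in C$.

(2) Let $D=\sqrt L(\g-1)$, and let $\ell$ be a non-negative form. For $w\in V$, set $J(w)=(\ell(D^iw))_{0\leq i\leq d}$, and give $\R^{d+1}$ the sup norm. By the Cayley--Hamilton theorem, $J(Dw)=BJ(w)$, where $B$ is the companion matrix of $D$. Hence
$$J(\g^kw)=(1+B/\sqrt L)^kJ(w).$$
The eigenvalues of $D$ have modulus at most $L^{-1/2}$. So, as $L\to\infty$, the matrix $B$ tends to the nilpotent shift $S$, uniformly in $\g$. The matrix $(1+B/\sqrt L)^k$ then has norm at most $e^{c|k|/\sqrt L}$ with $c=c(d)$, and it tends to $e^{tS}$ when $k/\sqrt L\to t$.

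Under $p_L$, the variable $k/\sqrt L$ converges in law to a Gaussian, with bounded exponential moments. The first coordinate of $e^{tS}(c_0,\dots,c_d)$ is the polynomial $\sum c_it^i/i!$, and its Gaussian $L^1$-norm is a norm on $\R^{d+1}$. So there is $K=K(d)$ such that, for all large $L$ and all $w$,
\begin{equation}\label{eq:jet}
K^{-1}|J(w)|\leq\sum_kp_L(k)\,|\ell(\g^kw)|\leq\sum_kp_L(k)\,|J(\g^kw)|\leq K|J(w)| .
\end{equation}

Write $x=e^{LA_\g}\xi$ with $\xi\in\Cb$. For $w=\xi$, the second term of \eqref{eq:jet} is $\ell(x)$. Hence $|J(\xi)|\leq K\ell(x)$ and $|J(x)|\leq K^2\ell(x)$. If $|w|_x\leq1$, then $|\ell(\g^kw)|\leq\ell(\g^kx)$ for every $k$, and so
$$|\ell(Dw)|\leq|J(w)|\leq K^2|J(x)|\leq K^4\ell(x).$$
Since $\ell$ is arbitrary, $\|D\|_x\leq K^4$.
\end{proof}

\subsection{Active elements}

We fix once and for all $L=L(d)\geq\max(L_0,10)$ so large that $a=\kappa/\sqrt L$ satisfies
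$$a\leq\frac1{10(d+1)}\quad\textrm{and}\quad\frac1{27a^4}>4L .$$
Given a parameter $0<\eta\leq1/L$, let
$$\ZZ=\ZZ(\G,\eta)=\{\g\in\G\smallsetminus\{1\}\mid\sigma(\g)\leq\eta\},\qquad\eps(\eta)=\min\Big(\eta,\frac1{4\sqrt L}\Big).$$
An element $\g\in\ZZ$ is \emph{active} at $x$ if $T_\g(x)\geq L$. Lemmas \ref{lem:zass} and \ref{lem:harnack}, together with \eqref{eq:norms}, give:

\begin{cor}\label{cor:active}
Let $x\in\Om$.
\begin{enumerate}
\item An element $\g$ active at $x$ satisfies $\|\g-1\|_x\leq a$ and $d_\Om(x,\g x)\leq1$. Hence the closed sets $\{T_\g\geq L\}$, $\g\in\ZZ$, form a locally finite family.
\item If $\g\in\G\smallsetminus\{1\}$ and $\|\g-1\|_x<\eps(\eta)$, then $\g\in\ZZ$ and $T_\g(x)>4L$.
\item Either the elements active at $x$ commute, or some unipotent $u\in\ZZ$ with $T_u(x)>4L$ commutes with all of them.
\end{enumerate}
\end{cor}

\section{Cores}\label{sec:cores}

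In Sections \ref{sec:cores}, \ref{sec:flow} and \ref{sec:deep}, the orbifold $M$ has finite volume. It may be decomposable in the first two. Note that $F_u=\varnothing$ if $u\neq1$ is unipotent, because the stabilizers in $\G$ of points of $\Om$ are finite.

\subsection{The canonical projection}

\begin{propo}\label{prop:proj}
Let $\g\in\ZZ$ with $F_\g\neq\varnothing$, and let $E$ be the span of $K_\g$. Then:
\begin{enumerate}
\item $K_\g=\Cb\cap E$. In particular, $F_\g$ is a section.
\item There is a unique positive projection $\Pi_\g$ onto $E$ which commutes with $\g$. Hence $\Pi_\g$ commutes with the centralizer of $\g$ in $\G$.
\item Every non-negative eigenform of $\g$ vanishes on $\ker\Pi_\g$.
\end{enumerate}
\end{propo}

\begin{proof}
Write $K=K_\g$ and $A=A_\g$. Let $x$ be in the relative interior of $K$. Then $x\in C$, and $x_t=e^{-tA}x$ lies in $K\cap C$ for all $t\geq0$.

We claim that the points $x_t$ are all $\eps$-thick for some $\eps>0$. Otherwise, there are $t_n\geq0$ and $g_n\in\G\smallsetminus\{1\}$ with $\eps_n=\|g_n-1\|_{x_{t_n}}\to0$. The element $\g$ is active at $x_{t_n}$. Replace $g_n$ by $[g_n,\g]$ as long as this commutator is non-trivial. By \eqref{eq:comm}, each step multiplies $\eps_n$ by at most $3a$, so the process stops. We may thus assume that $g_n$ commutes with $\g$. Applying $e^{t_nA}$ to
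$$-\eps_nx_{t_n}\leq g_nx_{t_n}-x_{t_n}\leq\eps_nx_{t_n},$$
we get $|g_nx-x|_x\leq\eps_n$. So $g_n$ lies in the finite stabilizer of $x$ for large $n$. Since $\sigma(g_n)\to0$, this forces $g_n=1$, a contradiction.

\medskip

By Lemma \ref{lem:packing}, there are $t_n\to\infty$ and $h_n\in\G$ such that the points $h_nx_{t_n}$ stay in a compact subset of $\Om$. The elements $h_n\g h_n^{-1}$ are active there, so they take finitely many values. After passing to a subsequence and multiplying $h_n$ by a fixed element, we may assume that $h_n$ commutes with $\g$. Choose representatives $y_n$ of $h_nx_{t_n}$ in a compact subset of $C$. Let $Q_n$ be the positive multiple of $e^{t_nA}h_n^{-1}$ which sends $y_n$ to $x$.

The maps $Q_n$ are positive and send $y_n$ to $x$, so they are bounded. They commute with $\g$ and satisfy $Q_nK=K$. Their inverses are bounded on $E$, because they preserve $K$ and send its relative interior point $x$ to $y_n$. So a subsequence converges to a map $Q$ which commutes with $\g$ and restricts to an automorphism of the cone $K$. Moreover, $Q_n\Cb=e^{t_nA}\Cb$, so $Q\Cb\subset K$ by Lemma \ref{lem:depth}.

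Set $\Pi=(Q|_E)^{-1}Q$. This is a projection onto $E$ which commutes with $\g$ and maps $\Cb$ onto $K$. Hence $\Cb\cap E=K$. The set $\Pi(C)$ is the relative interior of $K$, so $\Pi$ is positive.

\medskip

Let $\ell$ be a non-negative eigenform of $\g$. Then so is $\ell_n=\ell\circ Q_n^{-1}$, and $\ell_n(x)=\ell(y_n)$ is bounded. A limit $\ell'$ of the $\ell_n$ satisfies $\ell=\ell'\circ Q$. Hence $\ell$ vanishes on $\ker Q=\ker\Pi$.

Finally, let $\Pi'$ be another projection as in (2). The cone $K$ is the direct sum of its intersections with the eigenspaces of $\g$. So $E^*$ is spanned by eigenforms $\ell$ which are non-negative on $K$. Each $\ell\circ\Pi'$ is a non-negative eigenform on $V$, so it vanishes on $\ker\Pi$. Thus $\ker\Pi\subset\ker\Pi'$ and $\Pi=\Pi'$.
\end{proof}

\subsection{Some definitions}

A \emph{core} is a non-empty intersection of sets $F_\g$ with $\g\in\ZZ$. We also count $\Om$ as a core. The cores form a locally finite family of sections. For a core $F$, let
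$$\ZZ_F=\{\g\in\ZZ\mid F\subset F_\g\},\qquad\theta_F=\max\Big(L,\ \sup_{\g\in\ZZ\smallsetminus\ZZ_F}T_\g\Big).$$
The set $\ZZ_F$ is finite and contains no unipotent element. The function $\theta_F:F\to[L,\infty]$ is continuous. The set $F^\circ=\{\theta_F<\infty\}$ is the complement in $F$ of the smaller cores, so it is open and dense in $F$. We write $\theta=\theta_\Om$, and we denote by $N(\eta)$ the image of $\Om\smallsetminus\Om^\circ$ in $M$.

If $\Om$ is indecomposable, then $\ZZ_\Om=\varnothing$. Indeed, if $K_\g=\Cb$ and $\g\neq 1$, then the eigenspaces of $\g$ decompose $C$.

\begin{lemma}\label{lem:compact}
For every core $F$, the set $\{x\in F\mid\theta_F(x)\leq4L\}$ has relatively compact image in $M$. If $\ZZ_F=\varnothing$, then its points are $\eps(\eta)$-thick.
\end{lemma}

\begin{proof}
Let $\eps>0$ be the minimum of $\eps(\eta)$ and of the numbers $\sigma(\g)$, $\g\in\ZZ_F$. By Corollary \ref{cor:active}(2), the points of this set are $\eps$-thick. Now apply Lemma \ref{lem:packing}.
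\end{proof}

\section{Flowing out of the thin part}\label{sec:flow}

\subsection{Admissible vector fields}

Let $F$ be a core. A family of smooth functions $f_\g:F\to[0,1]$, $\g\in\ZZ\smallsetminus\ZZ_F$, is \emph{admissible} if it is $\G_F$-equivariant and:
\begin{itemize}
\item[(A1)] At every point $x$ of the support of $f_\g$, we have $T_\g(x)>2L$, and $\g$ commutes with all the elements active at $x$.
\item[(A2)] $\sum_\g f_\g\leq1$, with equality where $\theta_F\geq3L$.
\end{itemize}
Such families exist. Indeed, the condition on $x$ in (A1) defines an open set $U_\g$, by Corollary \ref{cor:active}(1). These sets cover $\{\theta_F\geq3L\}$, by Corollary \ref{cor:active}(3). It suffices to take an equivariant partition of unity subordinate to the $U_\g$ and to $\{\theta_F<3L\}$.

The associated \emph{admissible vector field} is the projectivization $X$ of
$$x\longmapsto-\sum_\g f_\g(x)\,A_\g x .$$
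If $x\in F_g$ with $g\in\ZZ$, then $g$ is active at $x$, so every $\g$ with $f_\g(x)>0$ preserves the span of $K_g$. Hence $X$ is tangent to $F$ and to all the smaller cores. Its Hilbert norm is at most $2a^2$. So its flow $(\Phi_t)_{t\in\R}$ is complete and preserves $F^\circ$. On $F^\circ$, consider the continuous function
$$\psi=\sum_{\g\in\ZZ\smallsetminus\ZZ_F}\max(T_\g-L,0).$$

\begin{lemma}\label{lem:flow}
Each term of $\psi$ is non-increasing along the orbits of $X$ in $F^\circ$, and $\psi$ decreases at rate at least $1$ while $\theta_F\geq3L$. Hence each of these orbits enters $\{\theta_F<3L\}$ and stays there.
\end{lemma}

\begin{proof}
Let $x(t)$ be an orbit and fix $t_0$. Let $\mathcal S$ be the finite set of those $g$ for which $x(t_0)$ is in the support of $f_g$. By (A1), the elements of $\mathcal S$ commute with each other. So, for $t<t'$ close to $t_0$,
$$x(t)=\exp\Big(\sum_{g\in\mathcal S}s_gA_g\Big)\,x(t'),\qquad\textrm{where } s_g=\int_t^{t'}f_g(x(\tau))\,d\tau\geq0 .$$
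If $\g$ is active at $x(t_0)$, then it commutes with $\mathcal S$, and Lemma \ref{lem:depth}(2) gives $T_\g(x(t))\geq T_\g(x(t'))+s_\g$. If it is not, then both its term in $\psi$ and $f_\g$ vanish near $x(t_0)$. We conclude by (A2).
\end{proof}

A point $y\in F$ is \emph{shallow in $F$} if $\theta_F(y)<3L$. By Lemma \ref{lem:flow}, every core has shallow points. Applying Corollary \ref{cor:active}(3) at one of them, we obtain:

\begin{cor}\label{cor:commute}
For every core $F$, the elements of $\ZZ_F$ commute.
\end{cor}

\subsection{Small values of $\eta$}

The next two propositions will be applied to geometric limits.

\begin{propo}\label{prop:gap}
There are finitely many $\G$-orbits of cores. If $\eta$ is small enough in terms of $\G$, then $F_\g=\varnothing$ for every $\g\in\ZZ(\G,\eta)$.
\end{propo}

\begin{proof}
By induction on the codimension, it suffices to fix a core $F$ and to show that the maximal cores $F'\subsetneq F$ lie in finitely many $\G$-orbits.

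Let $y$ be shallow in $F'$. Since $\theta_F(y)=\infty$, there is $x\in F^\circ$ near $y$ such that $\theta_F(x)>3L$ and $T_g(x)<3L$ for all $g\in\ZZ\smallsetminus\ZZ_{F'}$. Follow an admissible flow of $F$ from $x$ to a point $w$ with $\theta_F(w)=3L$. Choose $\g\in\ZZ\smallsetminus\ZZ_F$ with $T_\g(w)=3L$. By Lemma \ref{lem:flow}, $T_\g(x)\geq3L$, so $\g\in\ZZ_{F'}$. Hence $F'=F\cap F_\g$ by maximality.

Thus $F'$ is an intersection of sets $F_g$ with $g$ active at $w$. By Lemma \ref{lem:compact}, a translate of $w$ lies in a compact set depending only on $F$. Only finitely many elements are active on that set. This proves the first assertion.

It follows that the $\g\in\ZZ(\G,1/L)$ with $F_\g\neq\varnothing$ lie in finitely many conjugacy classes. They all have $\sigma(\g)>0$, which proves the second assertion.
\end{proof}

\begin{propo}\label{prop:W}
Assume that $F_\g=\varnothing$ for every $\g\in\ZZ$. Let $X$ be an admissible vector field on $M$, and let $Q\subset M$ be compact. Then there is a compact suborbifold $W$ with smooth boundary such that:
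\begin{itemize}
\item The interior of $W$ contains $Q$ and $\{\theta\leq4L\}$.
\item The field $X$ points strictly into $W$ along $\partial W$.
\item The map $(x,t)\mapsto\Phi_{-t}(x)$ is a diffeomorphism from $\partial W\times[0,\infty)$ to $M\smallsetminus\mathrm{int}(W)$.
\end{itemize}
\end{propo}

\begin{proof}
Let $h:M\to[0,1]$ be smooth, equal to $0$ where $\theta\leq3L$ and to $1$ where $\theta\geq4L$. Set $H(x)=\int_0^\infty h(\Phi_t(x))\,dt$. By Lemma \ref{lem:flow}, the integrand vanishes after a locally bounded time. So $H$ is smooth, and $XH=-h$.

Take $c$ larger than the maximum of $H$ on the compact set $Q\cup\{\theta\leq4L\}$, and let $W=\{H\leq c\}$. Every point of $W$ reaches $\{\theta\leq4L\}$ within time $c$, so $W$ is compact. On $\{H\geq c\}$ we have $XH=-1$, which gives the last two items.
\end{proof}

\section{A necessary condition for deep tubes}\label{sec:deep}

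In this section, $\Om$ is indecomposable. A \emph{maximal core} is a core which is maximal among those different from $\Om$.

Let $F=\Om\cap\Sph(E)$ be a maximal core. Then $F=F_\g$ for every $\g\in\ZZ_F$. By Corollary \ref{cor:commute} and Proposition \ref{prop:proj}(2), the projections $\Pi_\g$, $\g\in\ZZ_F$, are all equal. We denote this projection by $\Pi_F$. It commutes with $\G_F$, since $\G_F$ normalizes $\ZZ_F$. We call $\nu_F=\ker\Pi_F\simeq V/E$ the \emph{normal space} of $F$. Let $\Lambda_F$ be the abelian group generated by $\ZZ_F$.

\subsection{The meridian sphere}

\begin{lemma}\label{lem:sphere}
Let $y$ be shallow in a maximal core $F$. There is a topological sphere $\omega\subset C\cap(y+\nu_F)$ on which $\theta=3L$, and such that the radial projection from $y$ is a homeomorphism $\omega\to\Sph(\nu_F)$.
\end{lemma}

\begin{proof}
For $\g\in\ZZ_F$, let $B_\g=(y+\nu_F)\cap e^{3LA_\g}\Cb$. This is a closed convex neighborhood of $y$ in $y+\nu_F$. The $\g$-invariant cone $\Cb\cap\nu_F$ is zero, because all the eigenvectors of $\g$ in $\Cb$ lie in $E$. Hence $B_\g$ is compact.

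We claim that $B_\g\subset C$. Otherwise, let $e^{3LA_\g}\xi\in B_\g\cap\partial C$ with $\xi\in\Cb$. The non-negative forms which vanish at this point are those which vanish at every $\g^k\xi$. They make up a non-zero $\g$-invariant cone, which contains an eigenform $\ell$. But Proposition \ref{prop:proj}(3) shows that $\ell$ equals $\ell(y)>0$ on $y+\nu_F$. This proves the claim.

Let $\omega$ be the boundary in $y+\nu_F$ of the union of the finitely many sets $B_\g$. It is the radial graph of a continuous function, and $\max_{\g\in\ZZ_F}T_\g=3L$ on it. Suppose that $\theta(w)>3L$ for some $w\in\omega$, and let $\g\in\ZZ_F$ be active at $w$. By Corollary \ref{cor:active}(3), some $g\in\ZZ\smallsetminus\ZZ_F$ with $T_g(w)>3L$ commutes with $\g$. It then commutes with $\Pi_F$, so $T_g(y)=T_g(\Pi_Fw)>3L$. This is impossible, since $y$ is shallow.
\end{proof}

\subsection{Irreducibility of the normal space}

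\begin{propo}\label{prop:irr}
There is $R=R(d,\eta,v)$ with the following property. Assume that $M$ has volume at most $v$. If a maximal core $F$ is at distance at least $R$ from $\{\theta\leq3L\}$, then $\Lambda_F$ acts irreducibly on $\nu_F$.
\end{propo}

\begin{proof}
Suppose that $\Lambda_F$ preserves a subspace $0\neq\nu'\subsetneq\nu_F$. Let $\Om'=\Om\cap\Sph(E\oplus\nu')$, and let $\delta$ be the distance to $\Om'$. The function $\delta$ is $\Lambda_F$-invariant. Take $y$ and $\omega$ as in Lemma \ref{lem:sphere}. The sphere $\omega$ is connected, since $\dim\nu_F\geq2$, and it meets $\Om'$.

We claim that $\delta\geq R-1$ somewhere on $\omega$. Otherwise, triangulate $\omega$ by simplices of diameter less than $1$. Send each vertex to a point of $\Om'$ at distance less than $R-1$ from it, and extend affinely to a map $f:\omega\to\Om'$. Balls are convex, so the segment $[w,f(w)]$ lies in the open ball of radius $R$ around $w$. This ball misses $F$. Hence the inclusion of $\omega$ is homotopic to $f$ in $\Om\smallsetminus F$. After composition with the natural map $\Om\smallsetminus F\to\Sph(V/E)$, the inclusion becomes a homeomorphism, while $f$ becomes a map which is not onto. This is a contradiction.

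\medskip

So there are points $w_i\in\omega$ with $\delta(w_i)=3i$, for all integers $1\leq i\leq(R-1)/3$. We now bound their number.

They are $\eps(\eta)$-thick by Lemma \ref{lem:compact}. By Lemma \ref{lem:packing}(2), there are $g_i\in\G$ with $d_\Om(g_iw_i,p_i)\leq1$, where $p_i$ belongs to a set of at most $cv$ points of $\Om$, all $\eps(\eta)$-thick. The core $g_iF$ equals $F_\g$ for some $\g$ active at $g_iw_i$, and this $\g$ moves $p_i$ by at most $3$. By Lemma \ref{lem:packing}(1), the number of possible pairs $(p_i,g_iF)$ is therefore bounded in terms of $d$, $\eta$ and $v$.

If $R$ is large, then this pair is constant on a set $I$ of at least $m(d,\eps(\eta),2)$ indices. Fix $i_0\in I$, and for $i\in I$ let $h_i=g_{i_0}^{-1}g_i\in\G_F$. The points $h_iw_i$ are within distance $2$ of each other. Applying $\Pi_F$, we get $d_\Om(h_iy,y)\leq2$. By Lemma \ref{lem:packing}(1), there are $i\neq j$ in $I$ such that $\lambda=h_i^{-1}h_j$ satisfies $\|\lambda-1\|_y<\eps(\eta)$. Since $y$ is shallow, Corollary \ref{cor:active}(2) shows that $\lambda\in\ZZ_F\cup\{1\}$. Then
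$$3\leq|\delta(w_i)-\delta(w_j)|=|\delta(w_i)-\delta(\lambda w_j)|\leq d_\Om(w_i,\lambda w_j)\leq2,$$
a contradiction.
\end{proof}

\subsection{Normal crossings}

\begin{propo}\label{prop:locus}
If $\Lambda_F$ acts irreducibly on $\nu_F$ for every maximal core $F$, then $N(\eta)$ is a filling locus.
\end{propo}

\begin{proof}
We check Definition \ref{def:filling} for the family of maximal cores.

The group $\Lambda_F$ is abelian. So either $\dim\nu_F=1$, or $\dim\nu_F=2$ and some $\g\in\ZZ_F$ has non-real eigenvalues on $\nu_F$. The group $\G_F$ normalizes the finite set $\ZZ_F$, so a finite index subgroup centralizes it. This gives the first item.

\medskip

Let $F_i=\Om\cap\Sph(E_i)$, $i=1,\dots,r$, be distinct maximal cores with a common point. By Corollary \ref{cor:commute} applied to their intersection, the groups $\Lambda_{F_i}$ commute with each other. Let $i\neq j$. The positive map $\Pi_{F_i}$ commutes with $\Lambda_{F_j}$, so it preserves $E_j$. Thus
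$$E_j=(E_j\cap E_i)\oplus(E_j\cap\nu_{F_i}).$$
The last summand is $\Lambda_{F_i}$-invariant, and it is non-zero because $F_j\not\subset F_i$. Hence $\nu_{F_i}\subset E_j$. It follows that $V\to\bigoplus_iV/E_i$ is onto, which is the second item.

\medskip

Finally, assume that $F$ is a simplex. An element $g\in\ZZ$ which preserves $F$ fixes its vertices, since otherwise it would have an eigenvalue with non-positive real part. So $g\in\ZZ_F$. If an element of $\ZZ\smallsetminus\ZZ_F$ were active at a point of $F$, then Corollary \ref{cor:active}(3) would provide one which commutes with $\ZZ_F$, and so preserves $F$. Hence $\theta_F=L$ on $F$. In particular, $F$ meets no other maximal core. By Lemma \ref{lem:compact} and local finiteness, $F/\G_F$ is compact.
\end{proof}

\section{Geometric limits}\label{sec:limits}

\subsection{Construction of the limit}\label{ss:limit}

This construction is standard in hyperbolic geometry (see \cite{CEG}). Let $M_n=\Om_n/\G_n$ be indecomposable of volume at most $v$, and let $p_n\in M_n$ be $\eps$-thick for a fixed $\eps>0$. By Theorem \ref{benzecri}, after conjugating and passing to a subsequence, $\Om_n$ converges to a properly convex domain $\Om$, and lifts of $p_n$ converge to a point $p\in\Om$.

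The groups $\G_n$ meet a fixed neighborhood of $1$ only at $1$. So a subsequence converges in the Chabauty topology to a discrete group $\G\subset\Aut(\Om)$, and:
\begin{itemize}
\item Every $\g\in\G$ is the limit of elements $\g_n\in\G_n$, which are unique for large $n$. For $\g,\g'\in\G$, we have $(\g\g')_n=\g_n\g'_n$ for large $n$.
\item Every bounded sequence $g_n\in\G_n$ has a subsequence of the form $\g_n$ with $\g\in\G$.
\end{itemize}
We call $M=\Om/\G$ the \emph{geometric limit} of $(M_n,p_n)$.

\medskip

Let $Q\subset\Om$ be compact. Choose a smooth function $\beta\geq0$ on $\Om$ with compact support such that $\sum_{\g\in\G}\beta(\g^{-1}x)=1$ on a $\G$-invariant neighborhood of $Q$. Set
$$\varphi_n(x)=\sum_{\g\in\G}\beta(\g^{-1}x)\,\g_n\g^{-1}x .$$
On each compact subset of that neighborhood, $\varphi_n$ is defined for large $n$, converges smoothly to the identity, and satisfies $\varphi_n(\g x)=\g_n\varphi_n(x)$.

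Suppose that $g\varphi_n(x)=\varphi_n(x')$ with $x,x'\in Q$, $g\in\G_n$ and $n$ large. By \eqref{eq:norms}, $g$ is bounded, so $g=\g_n$ with $\g$ in a fixed finite set. It follows that $\g x=x'$. Thus $\varphi_n$ induces an orbifold embedding into $M_n$ of the image of $Q$ in $M$, which we still denote by $\varphi_n$. The Hilbert metrics converge on compact sets, so $M$ has volume at most $v$.

\subsection{Transplanting the flow}

A value of $\eta$ is \emph{good} for $M$ if $F_\g=\varnothing$ for every $\g\in\ZZ(\G,\eta)$, and no $\g\in\G$ has $\sigma(\g)=\eta$. By Proposition \ref{prop:gap}, all small values outside a countable set are good. The objects attached to $M_n$ carry the index $n$.

\begin{propo}\label{prop:transplant}
Let $\eta$ be good for $M$. Then the distance from $p_n$ to $N_n(\eta)$ tends to infinity. For large $n$, the component $U_n$ of $M_n\smallsetminus N_n(\eta)$ containing $p_n$ has the following properties.
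\begin{enumerate}
\item There is a diffeomorphism $M\to U_n$, and the induced homomorphisms $\G\to\G_n$ converge to the inclusion of $\G$ in $\mathrm{SL}^\pm(V)$.
\item The set $U_n\cap\{\theta_n\leq3L\}$ is non-empty and lies within a bounded distance of $p_n$.
\end{enumerate}
\end{propo}

\begin{proof}
By the choice of $\eta$, we have $\g\in\ZZ(\G,\eta)$ if and only if $\g_n\in\ZZ(\G_n,\eta)$ for large $n$. The elements of $\G_n$ which are active somewhere on a given compact subset of $\Om$ are bounded. So, for large $n$, they are of the form $\g_n$ with $\g$ in a fixed finite set. By Lemma \ref{lem:depth}(1), $\theta_n$ converges to $\theta$ uniformly on compact sets. Since $\theta$ is finite, the first assertion follows.

\medskip

Take an admissible family $(f_\g)$ for $M$, and take $W$ as in Proposition \ref{prop:W}, containing the image of $p$. Let $W_n=\varphi_n(W)$. For large $n$, the set $W_n$ contains $p_n$ and misses $N_n(\eta)$, and $\theta_n>3L$ near $\partial W_n$.

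Near $\partial W_n$, set $f_{\g_n}=f_\g\circ\varphi_n^{-1}$, and extend this equivariantly. These functions sum to $1$. They satisfy (A1) for large $n$. Indeed, $T_{\g_n}>2L$ on the support of $f_{\g_n}$ by continuity. If, for infinitely many $n$, an element $g_n$ is active at a point of this support in a fixed compact set, then its limit $g$ is active at a point of the support of $f_\g$. So $g$ commutes with $\g$, and $g_n$ commutes with $\g_n$ for large $n$.

Conditions (A1) and (A2) are stable under convex combinations. Using a cut-off function and any admissible family for $M_n$, we get an admissible family on all of $M_n$ which agrees with the above near $\partial W_n$. Its vector field $X_n$ converges to $X$ near $\partial W$. So, for large $n$, it points strictly into $W_n$ along $\partial W_n$.

\medskip

Let $U'_n$ be the union of $W_n$ and of the backward orbits of the points of $\partial W_n$. These orbits never return to $W_n$. So $U'_n$ is an open subset of $M_n\smallsetminus N_n(\eta)$, diffeomorphic to $W\cup(\partial W\times[0,\infty))$, that is, to $M$.

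By Lemma \ref{lem:flow}, we have $\theta_n>3L$ along these backward orbits, and $\psi_n\geq t$ after time $t$. The function $\psi_n$ is finite and continuous on $M_n\smallsetminus N_n(\eta)$, and $W_n$ is compact. Hence $U_n'$ is closed in $M_n\smallsetminus N_n(\eta)$, and $U'_n=U_n$.

The diffeomorphism agrees with $\varphi_n$ on $W$. So the induced homomorphism sends each element $\g$ of a finite generating set of $\G=\pi_1(W)$ to $\g_n$, which gives (1). The set in (2) lies in $W_n$, and it is non-empty by Lemma \ref{lem:flow}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thmB}}

The base points must be chosen before $\eta$, because the good values of $\eta$ depend on the limits.

Let $\eta_0=1/L$ and $\eps_0=\eps(\eta_0)$. By Lemmas \ref{lem:compact} and \ref{lem:flow}, each $M_n$ has $\eps_0$-thick points. By Lemma \ref{lem:packing}, they are covered by a bounded number of unit balls with $\eps_0$-thick centers. Along a subsequence, this number is constant, and the distance between any two centers is either bounded or tends to infinity. So there are $D>0$ and $\eps_0$-thick points $p_n^1,\dots,p_n^k\in M_n$ such that:
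\begin{itemize}
\item The distance between $p_n^i$ and $p_n^j$ tends to infinity if $i\neq j$.
\item Every $\eps_0$-thick point of $M_n$ is within distance $D$ of some $p_n^j$.
\end{itemize}
Along a further subsequence, each $(M_n,p_n^j)$ has a geometric limit $M^j$. Compact subsets of distinct $M^j$ embed disjointly in $M_n$ for large $n$. So the total volume of the $M^j$ is at most $v$.

\medskip

Choose $\eta\leq\eta_0$ which is good for all the $M^j$, and let $N_n=N_n(\eta)$. For large $n$, Proposition \ref{prop:transplant} shows that the component $U_n^j$ of $M_n\smallsetminus N_n$ containing $p_n^j$ is diffeomorphic to $M^j$ and contains the ball of radius $D$ around $p_n^j$. By item (2) of that proposition, the $U_n^j$ are distinct.

There is no other component. Indeed, $N_n(\eta_0)$ contains $N_n$ and is nowhere dense. So any component $U$ of $M_n\smallsetminus N_n$ contains a point outside $N_n(\eta_0)$. An admissible flow for the parameter $\eta_0$ joins this point to an $\eps_0$-thick point without meeting $N_n(\eta_0)$. Hence $U$ meets one of the balls of radius $D$, and $U=U_n^j$ for some $j$.

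\medskip

It remains to see that $N_n$ is a filling locus. By Proposition \ref{prop:transplant}, the set $\{\theta_n\leq3L\}$ stays within a bounded distance of $\{p_n^1,\dots,p_n^k\}$, so its distance to $N_n$ tends to infinity. For large $n$, this distance exceeds $R(d,\eta,v)$, and Propositions \ref{prop:irr} and \ref{prop:locus} apply. The three convergence statements were obtained in Section \ref{ss:limit} and Proposition \ref{prop:transplant}(1). \qed

\subsection{Proof of Theorem \ref{thmA}}

Consider the properly convex $d$-manifolds with finitely many components and volume at most $v$. By Propositions \ref{prop:gap} and \ref{prop:W}, they are interiors of compact manifolds. So they fall into countably many diffeomorphism types, represented by $X_1,X_2,\dots$

If the theorem fails, then for each $n$ there is an indecomposable $M_n$ of volume at most $v$ which is not a generalized Dehn filling of any of $X_1,\dots,X_n$. By Theorem \ref{thmB}, infinitely many $M_n$ are generalized Dehn fillings of the same orbifold. This orbifold embeds in $M_n$, so it is a manifold, and it is diffeomorphic to some $X_i$. This is a contradiction. \qed

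\subsection{Proof of Theorem \ref{thmC}}

Let $F=F_\g$ be a member of the family defining a filling locus of a closed manifold $\Om/\G$. The family is locally finite, so $F/\G_F$ is a closed aspherical manifold, of dimension $d-1$ or $d-2$. A finite index subgroup of $\G_F$ centralizes $\g$.

Under the hypothesis of (1), this is impossible. So the filling locus is empty, and (1) follows from Theorem \ref{thmA}.

Under the hypothesis of (2), an abelian subgroup $\Lambda$ of finite index in $\G_F$ acts cocompactly on $F$. Each $g\in\Lambda$ then has bounded displacement on $F$. By \eqref{eq:norms}, there is $t$ such that $gx\leq tx$ on the closed cone over $F$, so every extreme ray of this cone is fixed by $g$. The span of the cone is therefore a direct sum of subspaces on which $\Lambda$ acts by scalars, and the cone splits accordingly. By cocompactness, these subspaces are lines. Thus $F$ is a simplex, and $F/\G_F$ is a closed flat manifold. By the last item of Definition \ref{def:filling}, it is embedded and disjoint from the rest of the locus. \qed

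\end{document}
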